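# Absolute Galois acts faithfully on the deformation classes of Calabi–Yau manifolds: A Belyi-type theorem in Kodaira dimension zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed the set of hyperbolic dessins d'enfants, Galois-equivariantly, in the set of deformation classes of projective manifolds with trivial canonical bundle and finite fundamental group. Hence $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts faithfully on these classes, and every number field is the field of definition of one of them. We also show that every finite étale cover of $M_{0,n}$, and so every curve over $\overline{\mathbb Q}$, is birationally the base of a fibration with unirational fibers on a moduli space of such manifolds.

## 1. Introduction

Belyi's theorem [Be] implies that the absolute Galois group acts faithfully on the covers of the line with three branch points. Catanese asked whether it also acts faithfully on the deformation classes of surfaces of general type. Easton and Vakil [EV] proved faithfulness on the irreducible components of the moduli space, and Bauer, Catanese and Grunewald [BCG] answered the question in full. González-Diez and Jaikin-Zapirain [GJ] then proved faithfulness on regular dessins and on Beauville surfaces. Recently Buonerba [Bu] realized every number field as the field of moduli of a Hurwitz curve.

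In general type one can record arithmetic data by taking a branched cover, at the harmless price of enlarging the canonical class. When the canonical bundle must stay trivial, this freedom is lost. Moreover, deformations are then unobstructed, by the Bogomolov–Tian–Todorov theorem [Ti, To], so the universality of singularities [Va] that underlies [EV] has no counterpart. It is natural to ask whether the Galois action survives.

In this paper a *Calabi–Yau manifold* is a smooth connected projective variety with trivial canonical bundle and finite fundamental group. *Deformation equivalence* over $\overline{\mathbb Q}$ is the equivalence relation generated by smooth projective families over connected varieties. The Galois group permutes the classes, and the *field of definition* of a class is the fixed field of its stabilizer. *Kähler deformation equivalence* is the coarser relation generated by smooth families of compact Kähler manifolds over connected complex spaces.

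**1.1.** *Catanese's question in Kodaira dimension zero. Does $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ act faithfully on the deformation classes of Calabi–Yau manifolds?*

We show that it does. By a *cover* we mean a finite morphism $\beta\colon B\to\mathbb P^1$ from a smooth projective curve, possibly disconnected. Two covers are *equivalent* if they differ by isomorphisms of source and target. A cover is *hyperbolic* if its Galois closure has genus at least $2$, and is a *dessin* if it has at most three branch points.

**1.2.** *Main Theorem. — To each hyperbolic dessin $\beta$ one can attach a Calabi–Yau manifold $X_\beta$ over $\overline{\mathbb Q}$, well defined up to deformation equivalence, such that:*

*(a) $\sigma(X_\beta)$ is deformation equivalent to $X_{\sigma(\beta)}$ for every $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$;*

*(b) if $X_\beta$ and $X_{\beta'}$ are Kähler deformation equivalent, then $\beta$ and $\beta'$ are equivalent.*

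*Consequently every number field is the field of definition of a deformation class of Calabi–Yau manifolds. For every $\sigma\ne1$ there is a Calabi–Yau manifold $X$ over $\overline{\mathbb Q}$ that is not Kähler deformation equivalent to $\sigma(X)$.*

Allowing more branch points gives information on the birational geometry of the moduli spaces.

**1.3.** *Theorem. — Let $U$ be a connected finite étale cover of $M_{0,n}$, with $n\ge4$. There is a connected component $\mathcal M$ of the coarse moduli space of polarized Calabi–Yau manifolds that is irreducible and has a dominant rational map $\mathcal M\dashrightarrow U$ with unirational general fibers.*

*A smooth projective complex curve is the base of such a map from a component of this moduli space if and only if it is defined over $\overline{\mathbb Q}$.*

**Strategy.** Let $C$ be the Galois closure of $\beta$. We replace $C$ by a Fano manifold $F$ with the same deformations and periods, namely a moduli space of bundles on $C$. A finite extension $\Gamma$ of the Galois group acts on $F$. We build a $\Gamma$-equivariant Calabi–Yau manifold fibered over $F$, multiply it by further Calabi–Yau manifolds to make the action free, and take the quotient.

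Every deformation of the quotient retains the symmetry, and the symmetry pins down $C$. The dessin is then recovered from the cohomology of the universal cover. Unobstructedness lets us pass from small deformations to arbitrary ones by analytic continuation.

**1.4. Miscellaneous remarks.** *(a)* Our manifolds are not simply connected, and their universal covers are products. We do not settle Question 1.1 for manifolds of holonomy exactly $SU(n)$. Their dimensions are unbounded, as they must be if there are only finitely many Kähler deformation classes in each dimension.

*(b)* Several ingredients are borrowed. Using a free quotient of a product to make a group action part of the deformation type goes back to Beauville and Catanese, and is the mechanism of [BCG, GJ]. The properties of $F$ are classical [MN, NR, Ra]. The hypersurface in §2.3 is a variant of the twist construction of Hunt and Schimmrigk [HS]. Inducing free actions from cyclic subgroups, as in §2.4, is a standard device for flat manifolds. Lemma 2.8 is close to results of [DDH, EM], and uses Jarden's theorem as [GJ] does.

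*(c)* Theorem 1.3 applies, for example, to Fermat hypersurfaces of every degree and positive dimension. They are birational to the covers of $M_{0,n}$ given by $y_i^d=x_i-x_{i+1}$, with indices modulo $n-1$ and the last marked point at infinity.

## 2. The argument

We work over $\mathbb C$ unless stated otherwise. Integral cohomology is taken modulo torsion.

**2.1. Covers and moduli of bundles.** Let $\beta\colon B\to\mathbb P^1$ be a hyperbolic cover. Write $C\to\mathbb P^1$ for its connected Galois closure, $g\geq2$ for the genus of $C$, and $G$ for the Galois group. Then $B=(C\times\Omega)/G$ for a finite faithful $G$-set $\Omega$. Two covers are equivalent exactly when their triples $(C,G,\Omega)$ are isomorphic. If the reduced branch divisor $D$ has degree $n$, then
$$H^1(C,T_C)^G=H^1(\mathbb P^1,T_{\mathbb P^1}(-D)), \tag{1}$$
which is the tangent space to $M_{0,n}$. For a dessin it vanishes.

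Fix a line bundle $L$ of degree $1$ on $C$. Let $F$ be the moduli space of stable bundles of rank $2$ and determinant $L$, and put $N=K_F^{-1}$. We use the following known facts.

**2.2.** *Theorem. —*

*(a) [Ra] $F$ is a smooth projective variety of dimension $3g-3$ and Picard number one, and $N$ is ample. In particular $F$ is simply connected and $H^2(F,\mathbb R)=\mathbb R\,c_1(N)$.*

*(b) [MN] The $(1,3)$ Künneth component of $c_2(\mathcal U)$, for a universal bundle $\mathcal U$ on $C\times F$, gives an isomorphism of Hodge structures $H^1(C,\mathbb Z)(-1)\cong H^3(F,\mathbb Z)$.*

*(c) [NR] Deforming $F$ along with $C$ gives an isomorphism $H^1(C,T_C)\cong H^1(F,T_F)$.*

Define
$$\Gamma=\{(\varphi,M)\in G\times\operatorname{Pic}C:\ \varphi_*L\otimes M^2\cong L\},$$
with product $(\varphi,M)(\varphi',M')=(\varphi\varphi',\varphi_*M'\otimes M)$. This finite group is an extension of $G$ by $\operatorname{Pic}(C)[2]$. It acts on $F$ by $E\mapsto\varphi_*E\otimes M$. Any two choices of $L$ differ by a square, so the pair $(F,\Gamma)$ is independent of $L$ up to isomorphism.

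The isomorphisms in (b) and (c) are equivariant, with $\Gamma$ acting on $C$ through $G$. For (b), the bundle $\mathcal End\,\mathcal U$ is $\Gamma$-invariant, and the $(1,3)$ component of its second Chern class is four times that of $c_2(\mathcal U)$. For (c), the deformation of $F$ does not depend on how $L$ is deformed, because square roots of line bundles extend over infinitesimal deformations. For the same reason $(\varphi,M)$ extends to an isomorphism between the deformations of $F$ attached to $\xi$ and $\varphi_*\xi$, for each $\xi\in H^1(C,T_C)$.

Finally, the form
$$(\alpha,\alpha')\longmapsto\int_F\alpha\,\alpha'\,c_1(N)^{\dim F-3} \tag{2}$$
on $H^3(F,\mathbb Z)$ is a multiple of the intersection form of $C$. Indeed, it is a Hodge class, it is locally constant as $C$ varies, and a very general Jacobian has Picard number one.

**2.3. A Calabi–Yau manifold over $F$.** Choose $k\ge1$, depending only on $g$, so that $N^k$ is globally generated for every curve of genus $g$. Put $m=k|\Gamma|$, and note that $m\ge16$.

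The invariant sections of $N^m$ have no common zero. To see this at a given point, choose a section of $N^k$ that vanishes nowhere on its orbit, and multiply the $\Gamma$-translates. By Bertini's theorem, some $f\in H^0(F,N^m)^\Gamma$ has a smooth divisor.

Let $P\to F$ be the bundle of lines in $\mathcal E=\mathcal O\oplus N^{\oplus(m-1)}$, with its natural $\Gamma$-action. It has coordinates $x_0\in H^0(\mathcal O_P(1))$ and $x_1,\dots,x_{m-1}\in H^0(\mathcal O_P(1)\otimes N)$. The Euler sequence gives an equivariant isomorphism
$$K_P^{-1}\cong\mathcal O_P(m)\otimes N^m .$$
Thus
$$x_1^m+\dots+x_{m-1}^m-f\,x_0^m$$
is an invariant anticanonical section. Its divisor $Y$ is smooth. Where some $x_i$ with $i\ge1$ is nonzero, a derivative along the fiber is nonzero. At the remaining points $x_0\neq 0$ and $f=0$, so $df\ne0$.

Each fiber of $Y\to F$ is a hypersurface in $\mathbb P^{m-1}$. By the Lefschetz theorem, which allows singular hypersurfaces, it is connected and simply connected, and has the cohomology of $\mathbb P^{m-1}$ in degrees less than $m-2$.

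A covering space of $Y$ is therefore trivial near each fiber, and so comes from $F$. Hence $Y$ is simply connected. Proper base change and the Leray spectral sequence show that $H^i(P,\mathbb Z)\to H^i(Y,\mathbb Z)$ is an isomorphism for $i\le3$.

**2.4. Making the action free.** For a prime $p$, let $\tau$ act on $Q_p=(\mathbb P^{p-1})^6$ by cyclically permuting the coordinates in each factor. It has finitely many fixed points.

The cyclic permutation matrix has determinant $\pm1$, and there are six factors. So the invariant anticanonical sections are the invariant forms of multidegree $(p,\dots,p)$. They have no common zero, since they include the products of $p$-th powers of eigencoordinates. A general one defines a smooth divisor $Z_p\subset Q_p$ on which $\tau$ acts freely.

For $\gamma\in\Gamma$ of prime order $p$, put
$$A_\gamma=\{\psi\colon\Gamma\to Q_p:\ \psi(\gamma\delta)=\tau\psi(\delta)\text{ for all }\delta\in\Gamma\}.$$
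This is a product of copies of $Q_p$, on which $\Gamma$ acts by $(\delta'\psi)(\delta)=\psi(\delta\delta')$. The maps with values in $Z_p$ form an invariant subvariety. The element $\gamma$ has no fixed point on it, because $\gamma\psi=\psi$ implies $\psi(1)=\tau\psi(1)$.

Now set
$$A'=P\times\prod_{\gamma}(A_\gamma\times A_\gamma),\qquad A=A'\times(\mathbb P^{w+1})^\Omega .$$
Here $\gamma$ runs over all elements of prime order, and $w$ is the least even integer greater than $\dim A'$. The group $\Gamma$ permutes the last factors through its action on $\Omega$.

Write $A=\prod_iA_i$, where each $A_i$ is $P$, some $Q_p$, or $\mathbb P^{w+1}$, and put $\mathcal N=\bigoplus_i\mathrm{pr}_i^*K_{A_i}^{-1}$. A section $s=(s_i)$ of $\mathcal N$ cuts out a product $\widetilde X=\prod_iY_i$ of anticanonical divisors. Call $s\in H^0(A,\mathcal N)^\Gamma$ *admissible* if every $Y_i$ is a smooth divisor and $\Gamma$ acts freely on $\widetilde X$.

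Admissibility is a Zariski open condition. It is satisfied if we take $Y$ in $P$, $Z_p$ in each $Q_p$, and one fixed smooth hypersurface of degree $w+2$ in each $\mathbb P^{w+1}$. Indeed, no element of prime order then has a fixed point. For admissible $s$ we define
$$X_\beta=X_{\beta,s}=\widetilde X/\Gamma .$$

The admissible sections form a connected family. By §2.3, the Lefschetz theorem and the Künneth formula, $\widetilde X$ is simply connected and
$$H^2(\widetilde X,\mathbb Z)=H^2(A,\mathbb Z),\qquad H^3(\widetilde X,\mathbb Z)=H^3(F,\mathbb Z) \tag{3}$$
by pullback. In particular $\pi_1(X_\beta)=\Gamma$, and $H^1(\mathcal O_{X_\beta})=H^2(\mathcal O_{X_\beta})=0$.

The residue of $1/s_i$ is a nowhere vanishing top form on $Y_i$, and $\Gamma$ permutes these forms. Their exterior product is invariant: the factors $A_\gamma$ occur in pairs and $w$ is even, so no sign appears. It descends to $X_\beta$, which is therefore a Calabi–Yau manifold.

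We next recover the cover from this manifold.

**2.5.** *Proposition. — Let $\widetilde X/\Gamma$ and $\widetilde X'/\Gamma'$ be built from hyperbolic covers $\beta$ and $\beta'$. Suppose given an isomorphism $\Gamma\cong\Gamma'$ and a compatible isomorphism of graded rings $H^*(\widetilde X,\mathbb Z)\cong H^*(\widetilde X',\mathbb Z)$ that preserves the Hodge structure on $H^3$. Then $\beta$ and $\beta'$ are equivalent.*

*Proof.* For $\omega\in H^2(\widetilde X,\mathbb R)$, consider the form $\int_{\widetilde X}\alpha\,\alpha'\,\omega^{\dim\widetilde X-3}$ on $H^3(\widetilde X,\mathbb R)$. By (3), both $\omega$ and the class of $\widetilde X$ in $A$ are polynomials in $c_1(N)$ and the hyperplane classes of the projective bundle and projective spaces making up $A$. The Chern classes of $\mathcal E$ are polynomials in $c_1(N)$. Hence the pushforward of $\omega^{\dim\widetilde X-3}$ to $F$ is a multiple of $c_1(N)^{\dim F-3}$.

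By (2), our form is a multiple of the intersection form of $C$. When $\omega$ is Kähler the multiple is nonzero, by hard Lefschetz. So the given isomorphism induces a Hodge isomorphism $H^1(C,\mathbb Z)\cong H^1(C',\mathbb Z)$ that preserves the intersection form up to a scalar. The scalar is $\pm1$ by unimodularity, and is positive by the Riemann bilinear relations.

By the Torelli theorem, this isomorphism is induced, up to sign, by an isomorphism $C\cong C'$. The group $\operatorname{Aut}C$ acts faithfully on $H^1(C,\mathbb Z)$, and the image of $\Gamma$ there is $G$. Thus $C\cong C'$ carries $G$ to $G'$, compatibly with $\Gamma\cong\Gamma'$.

It remains to recover $\Omega$. For a real cohomology class $h$ of degree $2$, let $\nu(h)$ be the largest $j$ with $h^j\neq0$. By the Künneth formula, $\nu$ is additive over the factors of a product. Write $\widetilde X=X^\circ\times\prod_{\Omega}W_i$, with $X^\circ\subset A'$ and $W_i\subset\mathbb P^{w+1}$.

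A nonzero class on $W_i$ has $\nu=w$, and a nonzero class on $X^\circ$ has $0<\nu<w$. So $\nu(h)=w$ exactly when $h$ is a nonzero element of one of the lines $H^2(W_i,\mathbb R)$. These lines form a $\Gamma$-set isomorphic to $\Omega$. The triples $(C,G,\Omega)$ and $(C',G',\Omega')$ are therefore isomorphic. ∎

The construction also works in families. Let $\mathcal C\to T$ be a family of curves with $G$-action over a smooth variety, with a section that we use to define $L$. After a finite étale base change, the groups $\Gamma$ form a constant family. We obtain a family of $\Gamma$-varieties $A_t$.

The direct image of $K_P^{-1}$ on $F$ is a sum of nonnegative powers of $N$, and its higher direct images vanish. By Kodaira vanishing, $\mathcal N$ has no higher cohomology. Hence the spaces $H^0(A_t,\mathcal N)^\Gamma$ form a vector bundle over $T$. Let $S$ be its open subset of admissible sections.

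**2.6.** *Proposition. — Suppose the Kodaira–Spencer map of $\mathcal C\to T$ at $t$ has image $H^1(C,T_C)^G$. Then at each point $(t,s)\in S$, the Kodaira–Spencer map of the family $\{X_{\beta,s}\}$ is surjective. Hence the classifying map from $S$ to the Kuranishi space is a submersion there.*

*Proof.* We have $H^1(T_{X_\beta})=H^1(T_{\widetilde X})^\Gamma$, and an equivariant exact sequence
$$H^0(\widetilde X,\mathcal N)\longrightarrow H^1(\widetilde X,T_{\widetilde X})\longrightarrow H^1(\widetilde X,T_A|_{\widetilde X}). \tag{4}$$

We claim that $H^0(A,\mathcal N)$ surjects onto the first term, and $H^1(A,T_A)$ onto the last. By the Künneth formula we may check this on each factor $Y_i\subset A_i$, whose ideal sheaf is $K_{A_i}$. The first assertion follows from $H^1(\mathcal O_{A_i})=0$. For the second we need the vanishing of
$$H^2(A_i,T_{A_i}\otimes K_{A_i})=H^{1,a-2}(A_i)^\vee,\qquad a=\dim A_i .$$
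This is clear for $Q_p$ and $\mathbb P^{w+1}$, where $a\ge 6$. For $P$ we have $H^{1,a-2}(P)=H^{1,a-2}(F)\oplus H^{0,a-3}(F)$, which vanishes because $a-3>\dim F$.

Next, $H^1(T_A)=H^1(T_P)$, since projective spaces are rigid. Also
$$H^1(P,T_{P/F})=H^1(F,\mathcal End\,\mathcal E/\mathcal O)=0,$$
because this bundle is a sum of copies of $\mathcal O$ and $N^{\pm1}$, and Kodaira vanishing applies. So $H^1(T_A)^\Gamma$ injects into $H^1(T_F)^\Gamma=H^1(T_C)^G$. By hypothesis, varying $t$ produces all of $H^1(T_A)^\Gamma$.

Now take invariants in (4). Varying $t$ accounts for the last term, and varying $s$ accounts for the image of the first. This proves surjectivity. The last sentence follows because the Kuranishi space is smooth. ∎

**2.7. Proof of the Main Theorem.** Let $\beta$ be a hyperbolic dessin. It is defined over $\overline{\mathbb Q}$, and we carry out the construction over that field. The admissible sections form a nonempty open subset of a vector space, so the deformation class of $X_\beta$ is well defined. Each step of the construction commutes with $\sigma$. Thus $\sigma(X_{\beta,s})=X_{\sigma(\beta),\sigma(s)}$, which proves (a).

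For (b), consider compact Kähler manifolds $Z$ with trivial canonical bundle and finite fundamental group. These properties persist in Kähler families, since $c_1=0$ in $H^2(Z,\mathbb Z)$ (torsion included) and $H^1(\mathcal O_Z)=0$ together imply that $K_Z$ is trivial. The Kuranishi space of $Z$ is smooth [Ti, To]. We represent it by a ball over which the fibers are Kähler and the family is complete at every point.

Call $Z$ *stationary* if the Hodge structure on $H^3$ of the universal cover is constant over its Kuranishi space. By (1) and Proposition 2.6, with $T$ a point, every small deformation of $X_\beta$ is obtained by changing $s$ inside the same $A$. By (3), $X_\beta$ is stationary.

Being stationary is both open and closed in Kähler families. Indeed, suppose one fiber over a Kuranishi ball is stationary. Near that point the family is induced from the Kuranishi family of that fiber, so the period map of $H^3$ is constant on an open subset of the ball. The period map is holomorphic and the ball is connected, so it is constant everywhere. By completeness, every fiber over the ball is stationary.

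Thus every member of a chain of Kähler families from $X_\beta$ to $X_{\beta'}$ is stationary. Parallel transport along the chain gives an isomorphism of fundamental groups, and a compatible isomorphism between the cohomology rings of the universal covers. It preserves the Hodge structure on $H^3$. Proposition 2.5 now gives (b).

Finally, let $K\subset\overline{\mathbb Q}$ be a number field. Choose an elliptic curve $E$ over $K$ whose $j$-invariant generates $K$ and is not an algebraic integer. Then $E$ has no complex multiplication. By Belyi's theorem there is a dessin $\beta\colon E\to\mathbb P^1$ defined over $K$.

This dessin is hyperbolic. Otherwise its Galois closure would have genus one and be isogenous to $E$. All inertia groups would then have order at most $2$, and the Riemann–Hurwitz formula would require four branch points.

If $\sigma$ fixes $K$, it fixes $\beta$. If not, it changes $j(E)$, and so changes the equivalence class of $\beta$. By (a) and (b), the deformation class of $X_\beta$ has field of definition $K$. Given $\sigma\ne1$, any $K$ not fixed pointwise by $\sigma$ yields the last assertion. ∎

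For Theorem 1.3 we need covers whose moduli space is a prescribed cover of $M_{0,n}$. Let $\pi$ be the fundamental group of the sphere with $n\ge4$ labeled punctures, and let $\mathrm{Mod}=\pi_1(M_{0,n})$. This group acts on $\pi$ by outer automorphisms, and hence acts on the isomorphism classes of finite $\pi$-sets.

**2.8.** *Lemma. — Every finite-index subgroup $\Delta\subset\mathrm{Mod}$ is the stabilizer of the isomorphism class of a finite $\pi$-set $\Omega$. We may arrange that the loops around the punctures act on $\Omega$ with distinct orders, all at least $7$.*

*Proof.* We use two published results. The map $\widehat{\mathrm{Mod}}\to\operatorname{Out}\widehat\pi$ is injective [As]. An automorphism of the nonabelian free profinite group $\widehat\pi$ that preserves every open normal subgroup is inner [Ja].

So the stabilizers in $\widehat{\mathrm{Mod}}$ of the open normal subgroups of $\widehat\pi$ have trivial intersection. These stabilizers are closed. By compactness, there are finite-index normal subgroups $R_1,\dots,R_r$ of $\pi$ whose common stabilizer in $\mathrm{Mod}$ lies in $\Delta$.

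Choose distinct primes $\ell_1,\dots,\ell_r$ dividing none of the indices $[\pi:R_j]$, and put
$$R=\bigcap_j\,[R_j,R_j]\,R_j^{\ell_j}.$$
The group $\pi/R$ has a normal Sylow $\ell_j$-subgroup, isomorphic as a $\pi$-module to $H_1(R_j,\mathbb F_{\ell_j})$. By Gaschütz's formula, this module is the sum of a trivial module and $n-2$ copies of the regular representation of $\pi/R_j$. The kernel of the action of $\pi$ on it is therefore $R_j$. So $R$ determines every $R_j$, and the stabilizer of $R$ lies in $\Delta$.

Let $\Omega_0$ be the disjoint union of the sets $\pi/R'$, for $R'$ in the $\Delta$-orbit of $R$. Its class is fixed by $\Delta$. Conversely, an element of $\mathrm{Mod}$ fixing this class carries $R$ into its $\Delta$-orbit, and hence lies in $\Delta$.

Let $c_1,\dots,c_n$ be the loops around the punctures. Choose distinct primes $p_1,\dots,p_{n-1}\ge7$ not dividing $[\pi:R]$. Let $\pi$ act on $\mathbb Z/p_i$ by translations, with $c_i$ acting as $1$, $c_n$ as $-1$, and the other loops as $0$. The classes of these $\pi$-sets are fixed by $\mathrm{Mod}$. Their disjoint union with $\Omega_0$ has the required properties. ∎

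**2.9. Proof of Theorem 1.3.** Apply Lemma 2.8 to $\Delta=\pi_1(U)$. The points $u\in U$ above $x\in M_{0,n}$ then correspond bijectively to the covers $\beta_u$, branched over $x$, in the $\mathrm{Mod}$-orbit of $\Omega$. These covers are hyperbolic by Riemann–Hurwitz. An equivalence between two of them respects the labels of the branch points, since the inertia orders are distinct. Hence
$$\beta_u\text{ is equivalent to }\beta_{u'}\quad\Longrightarrow\quad u=u'. \tag{5}$$

By the Riemann existence theorem, there is an étale morphism $T\to U$, with $T$ irreducible, over which the Galois closures form an algebraic family. After a further étale base change, it has a section and $\Gamma$ is constant. By (1), the family satisfies the hypothesis of Proposition 2.6. Let $S\to T$ be the space of admissible sections. It is irreducible.

The line bundle $K_A^{-1}\otimes N$ is ample, because $\mathcal O_P(1)\otimes N$ is nef and relatively ample over $F$, and $N$ is ample on $F$. It has a natural linearization, so it descends to a polarization of each $X_{\beta,s}$. This gives a morphism from $S$ to the coarse moduli space of polarized Calabi–Yau manifolds [Vi]. Let $\mathcal M$ be the connected component containing the image.

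Since $H^1(\mathcal O)=H^2(\mathcal O)=0$, the space $\mathcal M$ is locally a finite quotient of a smooth Kuranishi space. It is thus normal and irreducible. By Proposition 2.6, $S\to\mathcal M$ is dominant.

By Proposition 2.5 and (5), the map $S\to U$ is constant on the fibers of $S\to\mathcal M$. As the characteristic is zero, it descends to a dominant rational map $\mathcal M\dashrightarrow U$.

All points $t\in T$ over a given $u$ yield isomorphic pairs $(A,\Gamma)$ with the same polarization. Their fibers $S_t$ therefore have the same image in $\mathcal M$. So a general fiber of $\mathcal M\dashrightarrow U$ is dominated by a single $S_t$, which is open in a vector space. It is unirational, as claimed.

For the last assertion, Belyi's theorem says that every curve over $\overline{\mathbb Q}$ is birational to a finite étale cover of $M_{0,4}$. Conversely, suppose $\mathcal M\dashrightarrow B$ is dominant with unirational general fibers, and $B$ has positive genus. Then $B$ is the Albanese image of a smooth projective model of $\mathcal M$. Each component of the moduli space is defined over $\overline{\mathbb Q}$, and hence so is $B$. ∎

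**2.10. Closing remarks.** The manifolds $X_\beta$ and $\sigma(X_\beta)$ have isomorphic fundamental groups. Their universal covers are deformation equivalent, because $M_g$ is connected. The dessin is thus recorded entirely in the way the fundamental group acts, and the simply connected case of Question 1.1 will need a different mechanism.

Braungardt [Br] asked whether every variety over $\overline{\mathbb Q}$ is birational to a finite étale cover of some $M_{g,n}$ (see also [SV]). We do not answer this. If it holds with $g=0$, then Theorem 1.3 shows that every variety over $\overline{\mathbb Q}$ is birationally the base of a fibration with unirational fibers on a Calabi–Yau moduli space.

## References

[As] M. Asada, *The faithfulness of the monodromy representations associated with certain families of algebraic curves*, J. Pure Appl. Algebra 159 (2001).

[BCG] I. Bauer, F. Catanese and F. Grunewald, *Faithful actions of the absolute Galois group on connected components of moduli spaces*, Invent. Math. 199 (2015).

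[Be] G. V. Belyi, *On Galois extensions of a maximal cyclotomic field*, Math. USSR Izv. 14 (1980).

[Br] V. Braungardt, *Covers of moduli surfaces*, Compos. Math. 140 (2004).

[Bu] F. Buonerba, *Belyi maps with bounded ramification and universal curves*, arXiv:2612.27302.

[DDH] S. Diaz, R. Donagi and D. Harbater, *Every curve is a Hurwitz space*, Duke Math. J. 59 (1989).

[EM] J. Ellenberg and D. B. McReynolds, *Arithmetic Veech sublattices of $SL(2,\mathbb Z)$*, Duke Math. J. 161 (2012).

[EV] R. Easton and R. Vakil, *Absolute Galois acts faithfully on the components of the moduli space of surfaces: A Belyi-type theorem in higher dimension*, arXiv:0704.3231.

[GJ] G. González-Diez and A. Jaikin-Zapirain, *The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces*, Proc. London Math. Soc. 111 (2015).

[HS] B. Hunt and R. Schimmrigk, *K3-fibered Calabi–Yau threefolds I: the twist map*, Internat. J. Math. 10 (1999).

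[Ja] M. Jarden, *Normal automorphisms of free profinite groups*, J. Algebra 62 (1980).

[MN] D. Mumford and P. Newstead, *Periods of a moduli space of bundles on curves*, Amer. J. Math. 90 (1968).

[NR] M. S. Narasimhan and S. Ramanan, *Deformations of the moduli space of vector bundles over an algebraic curve*, Ann. of Math. 101 (1975).

[Ra] S. Ramanan, *The moduli spaces of vector bundles over an algebraic curve*, Math. Ann. 200 (1973).

[SV] J. Sijsling and J. Voight, *On computing Belyi maps*, arXiv:1311.2529.

[Ti] G. Tian, *Smoothness of the universal deformation space of compact Calabi–Yau manifolds and its Petersson–Weil metric*, in Mathematical Aspects of String Theory, World Scientific, 1987.

[To] A. Todorov, *The Weil–Petersson geometry of the moduli space of $SU(n\ge3)$ (Calabi–Yau) manifolds I*, Comm. Math. Phys. 126 (1989).

[Va] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006).

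[Vi] E. Viehweg, *Quasi-projective Moduli for Polarized Manifolds*, Springer, 1995.
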